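\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist[enumerate]{itemsep=0pt,parsep=0pt,label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\FF{\mathbb{F}}\def\ZZ{\mathbb{Z}}\def\TT{\mathbb{T}}\def\WW{\mathbb{W}}
\def\Qp{\mathbb{Q}_p}\def\Cp{\mathbb{C}_p}\def\OK{\mathcal{O}_K}\def\OE{\mathcal{O}_E}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}\def\cZ{\mathcal{Z}}
\def\fb{\mathfrak{b}}\def\fc{\mathfrak{c}}\def\fd{\mathfrak{d}}\def\fD{\mathfrak{D}}
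\def\fm{\mathfrak{m}}\def\fq{\mathfrak{q}}\def\fS{\mathfrak{S}}
\def\bH{\mathbf{H}}\def\sM{\mathsf{M}}\def\Mbar{\overline{\mathsf{M}}}
\def\rbar{\overline{r}}\def\x{^{\times}}\def\inv{^{-1}}
\def\eqdef{\overset{\mathrm{def}}{=}}\def\hot{\mathbin{\widehat{\otimes}}}
\def\gen{\mathrm{gen}}\def\an{\mathrm{an}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cor}{cor}\DeclareMathOperator{\Fr}{Fr}
\newcommand{\dbra}[1]{(\!(#1)\!)}
\newcommand{\ddbra}[1]{[\![#1]\!]}

\title{Whittaker vectors and multivariable $(\varphi,\OK\x)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p\geq5$ be a prime and $K/\Qp$ a finite unramified extension. Let $\pi$ be the representation of $\GL_2(K)$ cut out by an absolutely irreducible Galois representation $\rbar$ in the mod $p$ cohomology of a tower of compact Shimura curves. We prove that $D_A(\pi)$ is a nonzero finite direct sum of copies of $D_A^{\otimes}(\rbar_v(1))$, as conjectured by Breuil-Herzig-Hu-Morra-Schraen. The local representation $\rbar_v$ is arbitrary, and there is no Taylor--Wiles or multiplicity one hypothesis. The proof interprets $D_A(\pi)$ as a Whittaker coefficient and uses a symmetry coming from the Fargues--Fontaine curve.
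\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p\geq5$, a totally real field $F$, and a place $v\mid p$ such that $K\eqdef F_v$ is unramified of degree $f$ over $\Qp$. Let $D\neq\mathrm{M}_2(\mathbb{Q})$ be a quaternion algebra over $F$ which splits at $v$ and at a single archimedean place, and let $(X_U)_U$ be its tower of Shimura curves, normalized as in \cite{BHHMS3}. Let $\FF$ be a finite field containing the residue field of $K$. The space
\[
\bH\eqdef\varinjlim_U H^1_{\text{\'et}}(X_U\times_F\overline{F},\FF)
\]
carries commuting actions of $G_F$, of $G\eqdef\GL_2(K)$ and of $G^v\eqdef(D\otimes_F\mathbb{A}_F^{\infty,v})\x$. For an absolutely irreducible continuous $\rbar:G_F\to\GL_2(\FF)$, with restriction $\rbar_v$ to $G_K$, we put
\begin{equation}\label{eq:pi}
\pi\eqdef\Hom_{U^v}\big(\overline{M}^v,\Hom_{G_F}(\rbar,\bH)\big)[\fm'].
\end{equation}
Here $U^v\subseteq G^v$ is any compact open subgroup, $\overline{M}^v$ is any finite-dimensional smooth representation of $U^v$, and $\fm'$ is any ideal in a commutative algebra of Hecke operators for $(G^v,U^v,\overline{M}^v)$. For $\overline{M}^v$ trivial and $\fm'=0$ we get the whole $\rbar$-eigenspace of level $U^v$. Other choices give the local factors of \cite{BD14} and \cite{EGS15}. The representation $\pi$ is admissible, with central character $\det(\rbar_v)\inv\omega\inv$, where $\omega$ is the mod $p$ cyclotomic character. We suppose that $\pi\neq0$.

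Breuil-Herzig-Hu-Morra-Schraen associate to $\pi$ a module $D_A(\pi)$ over a completed localization $A$ of $\FF\ddbra{\OK}$ (\cite{BHHMS2}), and to a representation $\rho$ of $G_K$ an \'etale $(\varphi,\OK\x)$-module $D_A^{\otimes}(\rho)$ over $A$ (\cite{BHHMS3}). They conjecture that $D_A(\pi)$ is, up to multiplicity, $D_A^{\otimes}(\rbar_v(1))$ (\cite[Conj.~3.1.2]{BHHMS3}). For the local factor in the minimal case, and under Taylor--Wiles hypotheses, this is known when $\rbar_v$ is sufficiently generic and
\begin{enumerate}
\item semisimple (\cite[Thm.~3.1.3]{BHHMS3});
\item reducible with only one Serre weight (\cite{Wang3});
\item reducible with any set of Serre weights (\cite[Thm.~1.1]{Wang4}).
\end{enumerate}
In (iii), genericity means that the ratio of the two characters of $\rbar_v$ on inertia is $\omega_f^{\sum_j(r_j+1)p^j}$, where $\omega_f$ is the fundamental character and
\begin{equation}\label{eq:generic}
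\max\{12,2f+1\}\leq r_j\leq p-\max\{15,2f+3\}\quad\text{for all }j.
\end{equation}
These proofs compute both sides, starting from the diagram of $\pi$ (\cite{DL21}). Both \cite{BHHMS3} and \cite{Wang4} ask for a conceptual proof that does not need genericity.

\medskip

We give such a proof. Our main result establishes the conjecture for $p\geq5$.

\begin{theorem}\label{thm:main}
For every $\pi$ as in \eqref{eq:pi} there are an integer $d\geq1$ and an isomorphism of \'etale $(\varphi,\OK\x)$-modules
\[
D_A(\pi)\cong D_A^{\otimes}(\rbar_v(1))^{\oplus d}.
\]
\end{theorem}

The assertions that $D_A(\pi)$ is finitely generated, \'etale and nonzero are part of the theorem. The representation $\rbar_v$ may for instance be scalar or tr\`es ramifi\'ee, and nothing is assumed at the other places. We do not treat $p\leq3$ or modular curves, and we do not compute $d$ in general. When the rank of $D_A(\pi)$ is known it determines $d$, which gives the following.

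\begin{corollary}\label{cor:main}
Keep the hypotheses of \cite[Thm.~1.1]{Wang4}, but replace \eqref{eq:generic} by $12\leq r_j\leq p-15$. Then $d=1$.
\end{corollary}

We also prove a purely local statement: for any admissible representation in the category $\cC$ of \cite{BHHMS2}, the module $D_A$ is \'etale (Proposition \ref{prop:local}).

\medskip

Here is the strategy. A character of $K$ with values in a perfectoid ring of characteristic $p$ is a section $y$ of $\cO(f)$ on the Fargues--Fontaine curve of $K$. It has $f$ zeros $x_1,\dots,x_f$. The fibre at $y$ of the dual of $D_A(\pi)$ turns out to be spanned by Frobenius-fixed Whittaker vectors for this character. The Shimura curve lives over one more point $x_0$. Using the Igusa stack of \cite{DvHKZ}, we show that the Whittaker vectors of $\bH$ depend only on the divisor $x_0+x_1+\cdots+x_f$, as long as the points are distinct. The monodromy in $x_0$ is the Galois action on $\bH$. By symmetry the same representation appears in each variable, and this produces the tensor product in $D_A^{\otimes}$. To determine the action of the symmetric group, and hence $\varphi$, we let $x_0$ and $x_1$ collide.

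This argument is modelled on the Whittaker construction of Drinfeld and Laumon (\cite{Dri83}, \cite{Lau87}). The description of $D_A^{\otimes}$ by divisors is due to \cite{BHHMS3}, following \cite{Far20}, and its relation to $\pi$ is studied further in \cite{BHHKMSS}. Kirillov models for the completed cohomology of modular curves appear in \cite{CW21}. Our treatment of the boundary uses the unipotent action on Igusa varieties of \cite{CS17} and \cite{How20}. The estimates of \S\ref{sec:whit} are in the spirit of the super-H\"older vectors of \cite{BR22}. For the finiteness of $D_A(\pi)$ we use the infinitesimal character in families of \cite{DPS}, and the method of symbols of Casimir operators, which is used in \cite{Sor26} for Banach representations with an infinitesimal character.

\subsection*{Organization of the article}

Section \ref{sec:prelim} collects the background. In \S\ref{sec:whit} we express $D_A$ by Whittaker vectors. In \S\ref{sec:finite} we prove that $D_A(\pi)$ is finitely generated, and that the local Galois representation is generically irreducible over the mod $p$ Hecke algebra. In \S\ref{sec:igusa} we compute Whittaker vectors on the Igusa stack, and in \S\ref{sec:sym} we derive the symmetry. Theorem \ref{thm:main} is proved in \S\ref{sec:main}.

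\subsection*{Notation}

We write $q\eqdef p^f$, $Q=p^e\eqdef|\FF|$, $k\eqdef\overline{\FF}$, $\OE\eqdef W(\FF)$ and $E\eqdef\OE[1/p]$. We identify $k$ with the residue field of $\Cp$. The embeddings $K\to E$ are $\sigma_j$ for $j\in\ZZ/f\ZZ$, where $\sigma_0$ is the given one and $\sigma_{j+1}\equiv\sigma_j^p$ modulo $p$ on $\OK$. We let $W_K$ be the Weil group, $\kappa:W_K\to K\x$ the reciprocity map sending geometric Frobenius elements to uniformizers, and $H_K\eqdef\ker\kappa$. The inertia group of a local field $L$ is $I_L$.

Let $n(a)\eqdef\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$, $N\eqdef n(K)$, $N_m\eqdef n(p^m\OK)$ and $g_0\eqdef\diag(p,1)$. Let $I_1$ be the upper pro-$p$ Iwahori subgroup, $G_0$ its quotient by its centre, and $\Lambda\eqdef\FF\ddbra{G_0}$, with maximal ideal $\fm_\Lambda$. Representations of $G$ are smooth and over $\FF$, unless stated otherwise.

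The letter $S=\Spa(R,R^+)$ denotes an affinoid perfectoid space over $k$, and $\varpi$ a pseudo-uniformizer of $R$. Exponents of $\varpi$ lie in $\ZZ[1/p]$. Almost mathematics refers to the ideal $R^{\circ\circ}$, and $P_*\eqdef\Hom_{R^+}(R^{\circ\circ},P)$ is the module of almost elements of $P$. We use the language of \cite{Sch17} and \cite{FS}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The functor $D_A$}

Fix a $\ZZ_p$-basis $(a_i)$ of $\OK$. The elements
\[
n(a_i),\qquad\diag(\exp(pa_i),\exp(-pa_i)),\qquad\left(\begin{smallmatrix}1&0\\pa_i&1\end{smallmatrix}\right)
\]
form an ordered basis of the $p$-valued group $G_0$. For $g$ in these three families we give $g-1$ the weight $1$, $2$, $1$ respectively. By \cite[\S5.3]{BHHMS1}, $\fm_\Lambda^t$ is the closed span of the ordered monomials of weight $\geq t$. The ring $\gr\Lambda$ is the enveloping algebra of a Lie algebra with basis $y_j,h_j,z_j$, the $\sigma_j$-components of the three families, whose only nonzero brackets are $[y_j,z_j]=h_j$.

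We have $\FF\ddbra{N_0}=\FF\ddbra{Y_0,\dots,Y_{f-1}}$, where $Y_j$ lifts $y_j$, and $A=\FF\dbra{Y_0}\langle(Y_j/Y_0)^{\pm1}\rangle$. Multiplication by $p$ and by $\OK\x$ on $N_0$ defines $\FF$-linear actions of $\varphi$ and $\OK\x$ on $A$. Note that $\varphi^e$ is the $Q$-th power map.

Let $\pi$ be any admissible representation with a central character, and $\pi^\vee$ its contragredient $\Lambda$-module. Put $\mathbf{Y}\eqdef\prod_jY_j$. The Banach $A$-module $D_A(\pi)$ is the completion of $\pi^\vee[1/\mathbf{Y}]$ for the filtration by the subspaces $\sum_{a\geq0}\mathbf{Y}^{-a}\fm_\Lambda^{t+af}\pi^\vee$. The group $\OK\x$ acts on it through $\diag(\OK\x,1)$. We use the following facts from \cite[\S3.1]{BHHMS2} and \cite[Rem.~2.6.2]{BHHMS3}.
\begin{enumerate}
\item The functor $D_A$ is exact. The formula $\beta(\mu)=\sum_{a\in\OK/p}n(a)\otimes\big((n(-a)\mu)\circ g_0\big)$ defines a continuous $A$-linear map $\beta:D_A(\pi)\to A\otimes_{\varphi,A}D_A(\pi)$.
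\item Let $\cC$ be the category of those $\pi$ for which $\gr(\pi^\vee)[1/\prod_jy_j]$ is finitely generated over $\FF[y_j^{\pm1}]$. It is stable under subquotients and extensions. For $\pi$ in $\cC$ the $A$-module $D_A(\pi)$ is finite free.
\end{enumerate}
If $\pi$ is in $\cC$ and $\beta$ is bijective, then $\beta\inv$ makes $D_A(\pi)$ an \'etale $(\varphi,\OK\x)$-module.

\subsection{The functor $D_A^{\otimes}$}

Let $X_S$ and $X'_S$ be the Fargues--Fontaine curves of $K$ and of $\Qp$, and $\nu:X_S\to X'_S$ the natural map. We write $\cO(m)$ and $\cO'(m)$ for their standard line bundles, and $B_m(S)\eqdef H^0(X_S,\cO(m))$. Since $\cO(f)=\nu^*\cO'(1)$, the trace gives a homomorphism
\[
\mathbf{e}:B_f(S)\to H^0(X'_S,\cO'(1))=1+R^{\circ\circ}.
\]
The map $y\mapsto\chi_y$, where $\chi_y(a)\eqdef\mathbf{e}(ay)$, identifies $B_f(S)$ with the group of continuous characters $K\to1+R^{\circ\circ}$. Given $y$, we make $R$ an $\FF\ddbra{N_0}$-algebra by $n(a)\mapsto\chi_y(a)\inv$. Put $\cZ\eqdef B_f\setminus\{0\}$. The open subspace $\cZ^\gen\subseteq\cZ$ where $|Y_0|=\cdots=|Y_{f-1}|$ is affinoid, with ring $A_\infty\hot_\FF k$, where $A_\infty$ is the completed perfection of $A$. An \'etale $(\varphi,\OK\x)$-module over $A$ thus gives a $K\x$-equivariant vector bundle on $\cZ^\gen$, with $p$ acting by $\varphi$.

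Let $\cP\eqdef\Spa\Cp^\flat$. The Lubin--Tate tower of $p$ gives an element $T\in\Cp^\flat$, and $\cP$ is an $H_K$-torsor over $\Spa k\dbra{T^{1/p^\infty}}=B_1\setminus\{0\}$. So a point $x\in\cP(S)$ gives a section $t_x\in B_1(S)$, whose divisor $\fd_x$ is the untilt of $S$ over $\Cp$. The group $W_K$ acts $k$-linearly on $\Cp^\flat$, by the Galois action corrected by a power of the absolute Frobenius, and $t_{xw}=\kappa(w)t_x$.

Let $\cP^{[m]}\subseteq\cP^m$ be the open subspace where the $m$ divisors are pairwise disjoint. We map $\cP^{[f]}$ to $\cZ$ by $y=t_{x_1}\cdots t_{x_f}$. By \cite[\S2.4]{BHHMS3}, the preimage $\cP^\gen$ of $\cZ^\gen$ is the union of the $W_K^f\rtimes\fS_f$-translates of the locus where $|x_i(T)|=|x_1(T)|^{p^{i-1}}$ for all $i$. It is a torsor over $\cZ^\gen$ under the kernel of $W_K^f\rtimes\fS_f\to K\x$. By construction (\cite[\S2.7]{BHHMS3}), the pullback of $D_A^{\otimes}(\rho)$ to $\cP^\gen$ is the equivariant bundle $\rho^{\boxtimes f}\otimes_\FF\cO$, where $\fS_f$ permutes the factors. Rescaling the coordinate $y$ by an element of $K\x$ does not affect these statements.

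\begin{lemma}\label{lem:criterion}
An \'etale $(\varphi,\OK\x)$-module over $A$ whose pullback to $\cP^\gen$ is equivariantly isomorphic to $(\rho^{\boxtimes f})^{\oplus d}\otimes_\FF\cO$ is isomorphic to $D_A^{\otimes}(\rho)^{\oplus d}$.
\end{lemma}

\begin{proof}
By descent the two modules become isomorphic over $A_\infty\hot k$. Spaces of morphisms between \'etale $(\varphi,\OK\x)$-modules are finite-dimensional over $\FF$. They do not change from $A$ to $A_\infty$ (\cite[\S2.6]{BHHMS3}). Expanding in an $\FF$-basis of $k$ shows that over $A_\infty\hot k$ they are tensored with $k$. We conclude by the Noether--Deuring argument.
\end{proof}

\subsection{Completed homology}\label{sec:global}

Let $\zeta$ be the Teichm\"uller lift of $(\omega\det\rbar)\inv$, viewed as a character of the centre of $G\times G^v$. Let $U_1^v$ be a normal open subgroup of $U^v$ acting trivially on $\overline{M}^v$. Consider the completed cohomology over $\OE$ of level $U_1^v$ and central character $\zeta$. We localize it at the maximal ideal attached to $\rbar$ in the Hecke algebra away from a large finite set of places. The completed Hecke algebra $(\TT,\fm)$ is noetherian and carries a lift $r:G_F\to\GL_2(\TT)$ of $\rbar$, with $\det r\equiv\det\rbar$ modulo $p$. The cohomology is $r$-typic (\cite[\S5]{Sch18}). Removing the factor $r$ and dualizing, we get a $\TT[G]$-module $\sM$. Put $\Mbar\eqdef\sM/p$ and $\Pi\eqdef\Mbar^\vee$. The following properties are standard.
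\begin{enumerate}[label=(G\arabic*)]
\item The space $\bH_n\eqdef r\otimes_\TT\Pi[\fm^n]$ is the part of $\bH^{U_1^v}$ which has central character $\zeta$ and is killed by the $n$-th power of the maximal ideal. Moreover $\Pi[\fm]=\Hom_{G_F}(\rbar,\bH)^{U_1^v}$.
\item The module $\sM$ is finite free over $\OE\ddbra{G_0}$, and $\Pi$ is injective among the smooth representations of $U^v/U_1^v\times I_1$ with central character $\zeta$.
\item Let $V$ be an irreducible locally algebraic representation of $G_0$, with algebraic part $\bigotimes_j(\Sym^{n_j}\otimes\det^{-n_j/2})$. Then $\TT$ acts semisimply on $\Hom^{\mathrm{cont}}_{G_0}(\sM,V)$, through points at which the $\sigma_j$-Hodge--Tate weights of $r$ differ by $n_j+1$.
\end{enumerate}
For (G2), note that $\mathrm{PGL}_2(K)$ has no element of order $p$. The quotient of the tower by $U^vI_1$ and the centre is therefore an orbifold curve with stabilizers of order prime to $p$, and after localization the relevant local systems have cohomology only in degree one; compare \cite{New13}. For (G3) see \cite{Eme06} and \cite{Ski09}.

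\section{Whittaker vectors}\label{sec:whit}

In this section $\pi$ is an arbitrary representation of $G$. We attach to it a sheaf $\WW(\pi)$ on $\cZ$ and compare this sheaf with $D_A(\pi)$. The main results are Proposition \ref{prop:local} and Proposition \ref{prop:nonzero}.

Let $y\in\cZ(S)$ and $\chi\eqdef\chi_y$. We give $R$ the spectral norm for which a chosen pseudo-uniformizer has constant absolute value, and $\pi\hot_\FF R$ the supremum norm. A \textbf{Whittaker vector} of level $m$ is an element $u\in\pi\hot R$ such that $n(a)u=\chi(a)u$ for $a\in p^m\OK$. The default level is $0$. For $m'\leq m$ the corestriction
\[
\cor(u)\eqdef\sum_{a\in p^{m'}\OK/p^m\OK}\chi(a)\inv n(a)u
\]
has level $m'$. Let $\Fr$ be the $Q$-th power map of $R$. The bijection $\phi\eqdef g_0^e\otimes\Fr$ takes level $m$ to level $m+e$. So $\Phi\eqdef\cor\circ\,\phi=\phi\circ\cor$ preserves each level, and $\|\Phi u\|\leq\|u\|^Q$. In particular a nonzero vector fixed by $\Phi$ has norm $\geq1$.

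Corestriction identifies the $\Phi$-fixed vectors of all levels. We denote this $\FF$-vector space by $\WW(\pi)_y(S)$. It defines a v-sheaf $\WW(\pi)$ on $\cZ$. The functor $\WW$ commutes with joint kernels of families of morphisms. The matrix $\diag(a,b)$ induces an isomorphism $\WW(\pi)_y\cong\WW(\pi)_{by/a}$. We make $\WW(\pi)$ equivariant under $K\x$ by $(au)(y)\eqdef\diag(a,1)u(ay)$.

\subsection{Analytic vectors}

In this subsection $\pi$ is admissible with a central character, and $y\in\cZ^\gen(S)$. We normalize the norm by $|Y_0|=\eta\eqdef1/2$, so that $\sup_{a\in p^m\OK}|\chi(a)-1|=\eta^{p^m}$. For a set $J$ of operators put $\|Ju\|\eqdef\sup_{\lambda\in J}\|\lambda u\|$. We call a Whittaker vector \textbf{analytic} if
\[
\|u\|_\an\eqdef\sup_{t\geq0}\eta^{-t}\|\fm_\Lambda^tu\|<\infty.
\]
The pairing with $\pi^\vee$ identifies Whittaker vectors with continuous $\FF\ddbra{N_0}$-linear maps $\pi^\vee\to R$. By the definition of $D_A(\pi)$ it gives an isometry
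\begin{equation}\label{eq:analytic}
\{\text{analytic Whittaker vectors}\}=\Hom_A^{\mathrm{cont}}(D_A(\pi),R).
\end{equation}
The transpose of $\beta$ is $\cor\circ\,g_0$, and $\Phi$ is the transpose of the $e$-th iterate of $\beta$ composed with $\Fr$. As $\beta$ is bounded, $\Phi$ preserves analytic vectors and
\begin{equation}\label{eq:Phi}
\|\Phi u\|_\an\leq c\,\|u\|_\an^Q
\end{equation}
for a constant $c$.

\begin{lemma}\label{lem:indep}
Let $R$ be a field and $u\neq0$ an analytic Whittaker vector. The vectors $n(a)u$, for $a$ in a set of representatives of $K/\OK$, are linearly independent. In particular $\Phi u\neq0$.
\end{lemma}

\begin{proof}
Take a relation $\sum_{a\in\Sigma}c_an(a)u=0$ with $\Sigma$ minimal and nonempty. Then $\Sigma$ contains two elements $a_0\neq a_1$. Let $m$ be large, $s\in1+p^{m+1}\OK$ and $t\eqdef\diag(s,1)$. We have $t-1\in\fm_\Lambda^{2p^m}$, so $\|tu-u\|=O(\eta^{2p^m})$. Also $t\,n(a)u=\chi(a(1-s\inv))\,n(a)tu$ for $a\in\Sigma$. Applying $t$ to the relation and eliminating $a_0$, we get
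\[
\Big\|\sum_{a\neq a_0}c_a\big(\chi((a-a_0)(1-s\inv))-1\big)n(a)u\Big\|=O(\eta^{2p^m}).
\]
The vectors in this sum are independent. Hence $|\chi((a_1-a_0)(1-s\inv))-1|=O(\eta^{2p^m})$, uniformly in $s$. But $(a_1-a_0)(1-s\inv)$ takes every value in $p^m\OK$, so the supremum over $s$ is at least $\eta^{p^m}$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:fixed}
Every Whittaker vector $u$ fixed by $\Phi$ is analytic.
\end{lemma}

\begin{proof}
Let $K_m\eqdef1+p^m\mathrm{M}_2(\OK)$, let $J$ be the augmentation ideal of $\FF\ddbra{K_m}$, and put $\epsilon_t\eqdef\|J^tu\|$. Fix $m>e$ so large that $\epsilon_1<1$. The uniform group $g_0^{-e}K_mg_0^e$ is the product of a lower triangular subgroup of $K_m$ and of $N_{m-e}$. Let $J'$ be its augmentation ideal. Writing monomials with the factors from $N_{m-e}$ on the right, we find
\[
\|J'^tu\|\leq\max_{0\leq i\leq t}\epsilon_i\,\eta^{(t-i)p^{m-e}}.
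\]
Since $N_0$ normalizes $K_m$, the equation $u=\Phi u$ gives
\[
\epsilon_t\leq\|J'^tu\|^Q\leq\max_{0\leq i\leq t}\epsilon_i^Q\,\eta^{(t-i)p^m}.
\]
For $i\geq1$ we have $\epsilon_i<1$. So for $t\geq1$ the term $i=t$ can be omitted, and $\epsilon_t\leq\epsilon_0^Q\eta^{tp^m}$ by induction.

The ring $\gr\Lambda$ is finite over the central subring generated by $y_j^{p^m}$, $h_j^{p^{m-1}}$, $z_j^{p^{m-1}}$. These are symbols of elements of $J$ and have weight at most $p^m$. Hence $\fm_\Lambda^{tp^m+c}\subseteq\Lambda J^t$ for a constant $c$ and all $t$. It follows that $\|u\|_\an<\infty$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $\pi$ be in $\cC$. Then $D_A(\pi)$ is an \'etale $(\varphi,\OK\x)$-module. On $\cZ^\gen$, the sheaf $\WW(\pi)$ is a local system of finite rank, and $\WW(\pi)\otimes_\FF\cO$ is the equivariant bundle attached to $\Hom_A(D_A(\pi),A)$. The functor $\pi\mapsto\WW(\pi)|_{\cZ^\gen}$ is exact on $\cC$.
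\end{proposition}

\begin{proof}
By Lemma \ref{lem:indep}, $\det\beta$ does not vanish at any point. So it is a unit and $D_A(\pi)$ is \'etale. By Lemma \ref{lem:fixed} and \eqref{eq:analytic}, $\WW(\pi)$ is the sheaf of fixed vectors of a bijective $\Fr$-semilinear operator on the vector bundle $\Hom_A(D_A(\pi),\cO)$. By Lang's theorem this is a local system which generates the bundle freely. Exactness follows from that of $D_A$.
\end{proof}

\begin{proposition}\label{prop:nonzero}
Suppose that $\pi^\vee$ is a nonzero free $\Lambda$-module. Let $b_1,\dots,b_s$ be commuting locally nilpotent endomorphisms of $\pi$, with joint kernel $\pi'$. Then $D_A(\pi')\neq0$.
\end{proposition}

\begin{proof}
Take $R$ to be a field. There is a nonzero analytic vector: project $\pi^\vee$ onto $\Lambda$, and send to zero the ordered monomials that do not lie in $\FF\ddbra{N_0}$. For $u$ analytic put
\[
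\varrho(u)\eqdef\limsup_{t\to\infty}\max_{|\alpha|=t}\|b^\alpha u\|_\an^{1/t}.
\]
For some $j$, the monomials $b^\alpha$ of degree $j$ kill $\pi^{I_1}$, so they map $\pi^\vee$ into $\fm_\Lambda\pi^\vee$. Hence $\varrho(u)\leq\eta^{1/j}<1$. By \eqref{eq:Phi} we have $\varrho(\Phi u)\leq\varrho(u)^Q$. By Lemma \ref{lem:indep}, $\varrho$ therefore takes arbitrarily small values on nonzero vectors.

If $D_A(\pi')=0$, then $(b_i):D_A(\pi)^s\to D_A(\pi)$ is surjective, hence open. This gives $c>0$ with $\max_i\|b_iu\|_\an\geq c\|u\|_\an$ for all $u$. Then $\varrho(u)\geq c$ for all $u\neq0$, a contradiction.
\end{proof}

\subsection{Torsion coefficients}

Now $\pi$ and $y\in\cZ(S)$ are again arbitrary. Put
\[
\cW_\varpi(\pi)\eqdef\varinjlim_{m,\,\cor}H^0\big(N_{-m},\pi\otimes_\FF R^+/\varpi\otimes\chi\inv\big).
\]
The operator $\phi$ induces bijections $\cW_\varpi(\pi)\to\cW_{\varpi^Q}(\pi)$.

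\begin{lemma}\label{lem:torsion}
We have $\WW(\pi)_y(S)=\big(\varprojlim_\varpi\cW_\varpi(\pi)_*\big)^{\phi=1}$. An element $w=(w_\varpi)$ of the right side is zero as soon as $\varpi^\delta w_\varpi=0$ for some $\varpi$ and some $0<\delta<1$.
\end{lemma}

\begin{proof}
Multiplication by $\varpi_1$ gives an injection $\cW_{\varpi_2}(\pi)\to\cW_{\varpi_1\varpi_2}(\pi)$. So if $\varpi^\delta w_\varpi=0$, then $w$ vanishes modulo $\varpi^{1-\delta}$. Applying powers of $\phi$ gives $w=0$.

If $u$ is fixed by $\Phi$, its corestriction to level $-em$ is $\phi^{-m}u$, of norm $\|u\|^{1/Q^m}$. These corestrictions define an element of the right side. It is nonzero if $u\neq0$, since then $\|u\|\geq1$.

Conversely, let $w$ be given. Put $\delta\eqdef Q^{-2}$ and represent $\varpi^\delta w_\varpi$ at some level $-m$ by $\varpi^\delta u\in\pi\otimes R^+$. Then $\|n(a)u-\chi(a)u\|\leq|\varpi|^{1-\delta}$ for $a\in p^{-m}\OK$. Extend the operator $\Phi$ of level $-m$ to $\pi\hot R$ by fixing coset representatives. It is additive, and still $\|\Phi u'\|\leq\|u'\|^Q$ for all $u'$. As $w$ is fixed by $\phi$, after increasing $m$ and corestricting $u$ we have $\|\Phi u-u\|\leq|\varpi|^{1-1/Q}$. So $\Phi^ju$ converges to a fixed vector $u_\infty$ with $\|u_\infty-u\|\leq|\varpi|^{1-1/Q}$. Each application of $\Phi$ raises the bound on $\|n(a)u-\chi(a)u\|$ to the power $Q$, so $u_\infty$ is a Whittaker vector. Its image is $w$ by the first paragraph.
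\end{proof}

\section{Finiteness}\label{sec:finite}

We keep the notation of \S\ref{sec:global}. We show that $\Pi[\fm^n]$ is in $\cC$ (Corollary \ref{cor:C}), and that the locus where $r|_{G_K}$ degenerates is negligible (Proposition \ref{prop:divisible}).

\subsection{The growth of Sen weights}

\begin{lemma}\label{lem:sen}
For each finite extension $L/\Qp$ there is a constant $c_L$ with the following property. Let $E'/\Qp$ be finite, $\rho:G_L\to\GL_2(\cO_{E'})$ continuous, and $\epsilon\in(0,1]$ rational. If $v_p(\tr\rho(g)-2)\geq\epsilon$ for all $g\in I_L$, then the Sen weights of $\rho$ have absolute value at most $c_L/\epsilon$.
\end{lemma}

\begin{proof}
All constants below depend only on $L$. Enlarge $E'$ so that it contains an element $\mu$ of valuation $\epsilon/3$.

\emph{Step 1.} Let $\cN$ be the $\cO_{E'}$-span of the $\rho(g)-1$ for $g\in I_L$. It is closed under products and normalized by $\rho(G_L)$. Its elements have trace, and hence also determinant, divisible by $\mu^3$. By Cayley--Hamilton they have square zero modulo $\mu^3(\cO_{E'}+\cN)$. So they anticommute modulo this ideal, and $abc\equiv-bac\equiv bca\equiv-abc$ for $a,b,c\in\cN$. Thus $\cN^3\subseteq\mu^3(\cO_{E'}+\cN)$. Replace the lattice $\cO_{E'}^2$ by $(\cO_{E'}+\mu\inv\cN+\mu^{-2}\cN^2)\cO_{E'}^2$. Then $\rho$ is unramified modulo $\mu$. By Hilbert's Theorem 90, $W(k)\otimes_{\ZZ_p}\rho$ has a basis in which all of $G_L$ acts by matrices $U_g\equiv1$ modulo $\mu$.

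\emph{Step 2.} We use the Tate--Sen formalism of \cite{BC08}. The ring $\widetilde{\mathbf{A}}^{(0,s]}$ has the valuation $\mathrm{val}_s(\sum p^i[x_i])=\inf_i(\mathrm{val}(x_i)+i/s)$. For $s=1$ it satisfies the Tate--Sen conditions, with subrings $\Lambda_n=\varphi^{-n}(\mathbf{A}_L^{(0,p^{-n}]})$ (\cite[Prop.~4.2.1]{BC08}). These conditions provide elements of trace one, normalized traces, and inverses of $\gamma-1$ on the kernels of these traces, with bounds on valuations. We have $\mathrm{val}_s\geq\mathrm{val}_1$ for $s\leq1$, with equality on Teichm\"uller elements. So a $\ZZ_p$-linear operator which lowers $\mathrm{val}_1$ by at most $c$ also lowers $\mathrm{val}_s$ by at most $c$. By density the conditions hold for all $s\leq1$, with the closures of the $\Lambda_n$ and with constants independent of $s$. They then hold coordinatewise on $\widetilde{\mathbf{A}}^{(0,s]}\otimes_{\ZZ_p}\cO_{E'}$, where $\cO_{E'}$ has the valuation $v_p/s$ and we use an orthogonal $\ZZ_p$-basis.

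By \cite[Prop.~3.2.6]{BC08} there are thus constants $c_0\geq1$, $c_1>0$ and $n$ with the following property. A cocycle $U$ on $G_L$ with $\mathrm{val}_s(U_g-1)>c_0$ is cohomologous to a cocycle $V$ on $\Gamma\eqdef\mathrm{Gal}(L(\mu_{p^\infty})/L)$ which has entries in the closure of $\Lambda_n\otimes\cO_{E'}$ and satisfies $\mathrm{val}_s(V_\gamma-1)\geq c_1$. We apply this to Step 1, with $s=p^{-m}$ and $m$ minimal such that $p^m\epsilon/3>c_0$.

\emph{Step 3.} The map $\theta\circ\varphi^{-m}:\widetilde{\mathbf{A}}^{(0,s]}\to\Cp$ satisfies $v_p(\theta\varphi^{-m}(a))\geq p^{-m}\mathrm{val}_s(a)$. If $n$ was taken large enough, it maps $\Lambda_n$ into $L'\eqdef L(\mu_{p^{m+n}})$ (\cite[\S III.2]{CC99}). We obtain a descent of $\Cp\otimes_{\Qp}\rho$ to a semilinear representation of $\Gamma$ on $(L'\otimes_{\Qp}E')^2$. Its matrices are congruent to $1$ up to valuation $c_1p^{-m}$, for the tensor product valuation.

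Fix an element $\gamma$ of infinite order in the wild inertia subgroup of $\Gamma$. On $L'$, the operator $\gamma-1$ raises valuations by at least $1/[L':\Qp]$. So on $(L'\otimes E')^2$ it raises them by at least $c_2p^{-m}$, with $c_2>0$. The eigenvalues $\lambda$ of the $E'$-linear operator $\gamma$ therefore satisfy $v_p(\lambda-1)\geq c_2p^{-m}$, whence $|\log\lambda|\leq p^m/c_2$. The Sen weights are the numbers $\log\lambda/\log\chi_{\mathrm{cyc}}(\gamma)$, and $p^m=O(1/\epsilon)$.
\end{proof}

\subsection{The graded module}

Let $L/K$ be a finite extension which trivializes $\rbar_v$. Let $\fb=(b_1,\dots,b_s)\subseteq\fm$ be the ideal generated by the elements $\tr r(g)-2$ for $g\in I_L$.

\begin{proposition}\label{prop:gr}
The central elements $h_j$ and $y_j^pz_j^p$ act nilpotently on $\gr(\Mbar/\fb\Mbar)$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $\cS\eqdef\OE\ddbra{G_0}\ddbra{x_1,\dots,x_s}$ act on $\sM$ by $x_i\mapsto b_i$. Fix an integer $\ell\geq4$ with $\ell^2>9pc_L^2$. We give the $x_i$ weight $\ell$, and $p$ an integer weight $w\geq\ell$. Let $\cS_w$ be the completion of $\cS[1/p]$ for the resulting norm, normalized by $|p|=p\inv$. It is a Banach algebra (\cite[\S4]{ST03}), with graded ring $(\gr\Lambda)[x_1,\dots,x_s,\mathbf{p}^{\pm1}]$, where $\mathbf{p}$ is the symbol of $p$.

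An $\OE\ddbra{G_0}$-basis of $\sM$, placed in weight $0$, defines a filtration on the $\cS/p$-module $\Mbar$. Its graded module $\gr_\ell\Mbar$ surjects onto $\gr(\Mbar/\fb\Mbar)$. Extend this set of generators to an exact sequence $\overline{P}_2\to\overline{P}_1\to\overline{P}_0\to\Mbar\to0$, with $\overline{P}_i$ finite filtered free over $\cS/p$, which stays exact on graded modules. As $\sM$ has no $p$-torsion, the sequence lifts to an exact sequence $P_2\to P_1\to P_0\to\sM\to0$ over $\cS$. For $w$ large the lifted matrices have the same symbols as their reductions. Then $\gr(\cS_w\otimes P_\bullet)$ is exact in the middle, so $\cS_w\otimes P_1\to\cS_w\otimes P_0$ is strict. Hence $\sM_w\eqdef\cS_w\otimes_\cS\sM$ is a Banach module, and
\begin{equation}\label{eq:grM}
\gr\sM_w=(\gr_\ell\Mbar)[\mathbf{p}^{\pm1}]\qquad\text{for }w\gg0.
\end{equation}

\emph{Step 2.} Let $\mathsf{e}_j,\mathsf{h}_j,\mathsf{f}_j$ be the standard basis of the $\sigma_j$-component of $\mathfrak{sl}_2(K)\otimes_{\Qp}E$. The Casimir operator
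\[
C_j\eqdef\mathsf{h}_j^2+2\mathsf{e}_j\mathsf{f}_j+2\mathsf{f}_j\mathsf{e}_j+1
\]
is central in the distribution algebra $D(G_0,E)$. Let $\mathfrak{X}$ be the generic fibre of $\operatorname{Spf}\TT$, and $\Delta_j\in\cO(\mathfrak{X})$ the discriminant of the $\sigma_j$-component of the Sen polynomial of $r|_{G_K}$. A power of $\fm$ maps $\sM$ into its radical as an $\OE\ddbra{G_0}$-module. So $\cO(\mathfrak{X})$ acts on $D(G_0,E)\otimes\sM$ and on $\sM_w$. By (G3), the endomorphism $C_j-\Delta_j$ of the finite free module $D(G_0,E)\otimes\sM$ becomes zero after any map to a locally algebraic representation. Locally algebraic functions are dense among locally analytic ones, so it is zero. Thus $C_j=\Delta_j$ on $\sM_w$.

On $\sM_w$ the $b_i$ have norm at most $p^{-\ell/w}$. The action of $\cO(\mathfrak{X})$ therefore factors through an affinoid subdomain on which $v_p(b_i)\geq\ell/w$. By Lemma \ref{lem:sen}, the spectral radius of $C_j$ on $\sM_w$ is at most $(c_Lw/\ell)^2$.

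\emph{Step 3.} Take $w=2p^n\pm1$ with $n$ large. Since $p\geq5$, we have $2(p-1)p^{n-1}<w<(p-1)p^n$. So for $g-1$ of weight $1$ or $2$, the only dominant term of $\log g$ is $(g-1)^{p^n}/p^n$. Up to nonzero scalars, the symbols of $\mathsf{e}_j$, $p\mathsf{h}_j$, $p\mathsf{f}_j$ are thus $\mathbf{p}^{-n}$ times $y_{j-n}^{p^n}$, $h_{j-n}^{p^n}$, $z_{j-n}^{p^n}$. In $p^{2n+2}C_j$, the term coming from $\mathsf{h}_j^2$ has weight $4p^n$, and the two middle terms have weight $2p^n+w$. Hence, up to a unit, the symbol of $C_j$ is
\[
h_{j-n}^{2p^n}\quad\text{if }w=2p^n+1,\qquad\qquad y_{j-n}^{p^n}z_{j-n}^{p^n}\quad\text{if }w=2p^n-1.
\]
In both cases the norm of $C_j$ in $\cS_w$ is at least $p^{2n-1}$. By the choice of $\ell$ this exceeds its spectral radius on $\sM_w$. So the symbol acts nilpotently on $\gr\sM_w$, and we conclude by \eqref{eq:grM}.
\end{proof}

\begin{corollary}\label{cor:C}
For all $n$, the representations $\Pi[\fm^n]$ and $\bH_n$ are in $\cC$.
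\end{corollary}

\begin{proof}
After inverting the $y_j$, all $h_j$ and $z_j$ act nilpotently on $\gr(\Mbar/\fb\Mbar)$. So $\Pi[\fb]$ is in $\cC$. The representations in question are successive extensions of subrepresentations of $\Pi[\fb]$.
\end{proof}

\subsection{Generic irreducibility}

Let $\fc_1\subseteq\TT$ be the annihilator of $\mathrm{M}_2(\TT)/\TT[r(W_K)]$. Let $\fc_2$ be the ideal generated by the entries of $\Sym^2r(\tau)-1$ for $\tau\in H_K$. Put $\fc\eqdef\fc_1\fc_2$.

\begin{proposition}\label{prop:divisible}
For every $n$ there is $n'$ such that $\Pi[\fm^n]\subseteq\fc\,\Pi[\fm^{n'}]$.
\end{proposition}

\begin{proof}
Choose wild inertia elements $\gamma_1,\dots,\gamma_f$ whose images under $\kappa$ topologically generate $1+p\OK$. Put $\alpha_i\eqdef\tr r(\gamma_i)-2\in\fm$. We claim that every prime $\fq$ containing $(p,\fc,\alpha_1,\dots,\alpha_f)$ contains $\fb$.

Let $\rho$ be the reduction of $r|_{G_K}$, over an algebraic closure of $\operatorname{Frac}(\TT/\fq)$. If $\fq\supseteq\fc_1$, then $\rho$ is reducible. If $\fq\supseteq\fc_2$, then $\rho$ has abelian projective image, so either it is reducible or this image has order $4$. In the last case $\rho$ has finite image, as $\det\rho$ does. If $\rho$ is reducible, the kernel of $\rho^{\mathrm{ss}}$ is closed because $\tr\rho$ is continuous. It contains the commutators and the $\gamma_i$, hence a subgroup of finite index of $I_K$. So in all cases $\tr\rho(g)$ is algebraic over $\FF$ for $g\in I_K$. It then equals $\tr\rbar(g)$, which proves the claim.

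Say that a finitely generated $\Lambda$-module $P$ has dimension $\leq m$ if $\dim_\FF P/\fm_\Lambda^tP=O(t^m)$. By the claim and Proposition \ref{prop:gr}, $\Mbar/(\fc,\alpha_1,\dots,\alpha_f)\Mbar$ has dimension $\leq f$. There is $j$ such that each $\alpha_i^{jt}$ kills $\Mbar/\fm_\Lambda^t\Mbar$. Hence $\Mbar/\fc\Mbar$ has dimension $\leq2f$. As $\Lambda$ has dimension $3f$, all the modules $\Mbar/\fc^m\Mbar$ are torsion.

The Artin--Rees lemma holds for ideals of $\TT$ acting on $\Mbar$, since the Rees modules are finitely generated over polynomial rings over $\Lambda$. It shows that $\Mbar[\fc]$ injects into some $\Mbar/\fc^m\Mbar$. As $\Mbar$ is free over $\Lambda$, we get $\Mbar[\fc]=0$. So generators of $\fc$ define an injection of $\Mbar$ into a finite sum of copies of $\Mbar$. By Artin--Rees again, there is $n'$ such that $\fc\mu\subseteq\fm^{n'}\Mbar$ implies $\mu\in\fm^n\Mbar$. The proposition is the dual statement.
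\end{proof}

\section{The Igusa stack}\label{sec:igusa}

We compute the Whittaker vectors of $\bH$ by cutting the Hodge--Tate period domain $\mathbb{P}^1$ into an open cell and a point. The main results are Proposition \ref{prop:cell} and Proposition \ref{prop:boundary}.

\subsection{The fibre product formula}

Daniels-van Hoften-Kim-Zhang prove that a Shimura variety of abelian type at infinite level is the fibre product, over $\mathrm{Bun}_G$, of an Igusa stack and a flag variety (\cite[\S1.2]{DvHKZ}). The identification is Hecke equivariant, and the absolute Frobenius of the first factor acts trivially on the product (\cite[Def.~5.4]{Kim}). We apply this to $\operatorname{Res}_{F/\mathbb{Q}}D\x$, and take the fibre over the trivial bundles at the $p$-adic places other than $v$. The result reads as follows.

\begin{theorem}[\cite{DvHKZ}]\label{thm:igusa}
There is a v-stack $\mathcal{I}$ over $k$, with an action of $G^v$ and an invariant map $i\mapsto\cE_i$ to the stack of rank two bundles on the curve of $K$, with the following property. For a divisor $\fd$ of degree one on $X_S$, let $\cX_\fd$ be the stack over $S$ of triples
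\[
(i,s_1,s_2),\qquad i\in\mathcal{I},\quad s_1,s_2\in H^0(\cE_i),\quad\dv(s_1\wedge s_2)=\fd,
\]
where $G$ acts on the right on $(s_1,s_2)$. For $x\in\cP(S)$ there is a natural $G\times G^v$-equivariant isomorphism $\cX_{\fd_x}\cong(\varprojlim_UX_{U,\Cp}^\diamond)\times_{\cP,x}S$. The resulting maps $x^*:\bH\to H^1(\cX_{\fd_x},\FF)$ satisfy $(xw)^*=x^*\circ w$ for $w\in W_K$.
\end{theorem}

The last assertion is where the condition on Frobenius enters, together with the fact that the absolute Frobenius acts trivially on \'etale cohomology.

\begin{remark}
The two usual normalizations of the canonical model lead to modifications $\cO^2\subseteq\cE_i$ or $\cE_i\subseteq\cO^2$. In the first case, a function on the set of components on which $G$ acts by $\vartheta\circ\det$ has the form $\vartheta(s_1\wedge s_2/t_x)$, locally on $\mathcal{I}$. Inertia acts on it by $\vartheta\inv\circ\kappa$, so twisting $\pi$ by $\vartheta\circ\det$ twists $\rbar_v$ by $\vartheta\inv$. In the second case it twists $\rbar_v$ by $\vartheta$. The central character $\det(\rbar_v)\inv\omega\inv$ shows that we are in the first case.
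\end{remark}

Let $y\in\cZ(S)$, and let $Y$ be a spatial diamond over $S$ with an action of $N$. Put
\[
\cW^j_\varpi(Y,y)\eqdef\varinjlim_{m,\,\cor}H^j\big([Y/N_{-m}],\cO^+/\varpi\otimes\chi_y\inv\big).
\]
We use two general facts. Suppose first that $S$ and $S'=\Spa(R',R'^+)$ lie over a perfectoid field $C$. Then base change to $S\times_CS'$ tensors these groups with $R'^+$ over $\cO_C$, up to almost isomorphism. This is seen on a hypercover by affinoid perfectoid spaces, since $R'^+$ is flat over $\cO_C$. Suppose next that $S$ is strictly totally disconnected. Then these groups are the sections of sheaves on $\pi_0(S)$, whose stalks are the groups attached to the components (\cite[Prop.~14.9]{Sch17}).

\begin{lemma}\label{lem:primitive}
For $x\in\cP(S)$, the map $x^*$ induces an almost isomorphism $\cW_\varpi(\bH)\cong\cW^1_\varpi(\cX_{\fd_x},y)$. It takes $\phi$ to the composite of $g_0^e$ and the $Q$-th power map of $\cO^+$.
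\end{lemma}

\begin{proof}
By the primitive comparison theorem (\cite[Thm.~5.1]{Sch13}) and base change, $H^j(\cX_{\fd_x},\cO^+/\varpi)$ is almost $\varinjlim_UH^j(X_{U,\Cp},\FF)\otimes_\FF R^+/\varpi$. For $j=0$ the group $N$ acts trivially. So the row $j=0$ of the colimit of the Hochschild--Serre spectral sequences is killed by all $\chi_y(a)-1$. These elements generate an open ideal of $R^+$, and their set is stable under $p$-th roots. Hence this row is almost zero.
\end{proof}

\subsection{The open cell}

Let $\fD$ be a divisor of degree $f+1$ on $X_S$. Let $\cY_\fD$ be the stack over $S$ of triples $(i,s_1,\overline{s})$, where $s_1$ is a nowhere vanishing section of $\cE_i$ and $\overline{s}$ is a section of $(\cE_i/s_1)(f)$ with divisor $\fD$. The lifts $s\in H^0(\cE_i(f))$ of $\overline{s}$ form a $B_f$-torsor over $\cY_\fD$. Let $\cL$ be the invertible $\cO^+$-module of functions $\Psi$ on this torsor such that
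\[
\Psi(s_1,s+bs_1)=\mathbf{e}(b)\Psi(s_1,s)\qquad\text{for }b\in B_f.
\]
Let $H^j_c(\cY_\fD,\cL/\varpi)$ be the colimit of the cohomology groups with support in closed quasi-compact subsets. These groups have a Frobenius, given by $(\phi\Psi)(s_1,s)\eqdef\Psi(Qs_1,s)^Q$. They also have an action of $G^v$, and an action of the centre of $G$ by scaling $(s_1,s)$. All of this depends only on $\fD$.

Let $\cB_\fd\subseteq\cX_\fd$ be the closed locus where $s_1$ vanishes along $\fd$.

\begin{proposition}\label{prop:cell}
Let $x\in\cP(S)$, $y\in\cZ(S)$, $\fd\eqdef\fd_x$ and $\fD\eqdef\fd+\dv(y)$. There is a long exact sequence
\[
\cdots\to H^j_c(\cY_\fD,\cL/\varpi)\xrightarrow{\ \alpha_{\fd,y}\ }\cW^j_\varpi(\cX_\fd,y)\xrightarrow{\ \partial\ }\cW^j_\varpi(\cB_\fd,y)\to\cdots.
\]
It depends only on $(\fd,y)$, is functorial in $S$, and commutes with $\phi$, with $G^v$ and with the centre. For $a\in K\x$ we have $\alpha_{\fd,ay}=\diag(1,a)\circ\alpha_{\fd,y}$.
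\end{proposition}

\begin{proof}
Consider the map $\cX_\fd\setminus\cB_\fd\to\cY_\fD$ given by $s=ys_2$. For a point of $\cY_\fD$, the quotient $\overline{s}/y$ is a section of $\cE_i/s_1$ with divisor $\fd$. Its lifts $s_2$ exist pro-\'etale locally, and form a torsor under $H^0(\cO)=K$. So our map is an $N$-torsor. The section $s=ys_2$ identifies the pullback of $\cL$ with $\cO^+\otimes\chi_y\inv$.

Define a coordinate $\xi$ on $\cX_\fd$, with values in $\mathbb{P}^1$, by $s_2=\xi s_1$ along $\fd$. Then $\cB_\fd=\{\xi=\infty\}$, and $n(a)$ acts by $\xi\mapsto\xi+a$. Consider the closed subset $Z_m\eqdef\{|\xi|<|p|^{-m-1/2}\}$ and its quasi-compact open neighbourhood $O_m\eqdef\{|\xi|\leq|p|^{-m-3/4}\}$. The complements of the $Z_m$ are quasi-compact and open, with intersection $\cB_\fd$. Passing to the limit in the sequences for cohomology with supports, we get the required sequence with first term
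\[
\varinjlim_mH^j_{Z_m}\big([\cX_\fd/N_{-m}],\cO^+/\varpi\otimes\chi_y\inv\big).
\]
The translates of $O_m$ under $N/N_{-m}$ are disjoint and locally finite. So $[O_m/N_{-m}]$ is open in $\cY_\fD$, and the image $\overline{Z}_m$ of $Z_m$ is closed. By excision the $m$-th term is $H^j_{\overline{Z}_m}(\cY_\fD,\cL/\varpi)$. On a class supported in one sheet of a finite covering, the trace is pushforward from that sheet. So the transition maps just enlarge the support. The $\overline{Z}_m$ are quasi-compact and their interiors cover $\cY_\fD$, so the colimit is $H^j_c$.

On functions, $\alpha_{\fd,y}$ is given by $(\alpha_{\fd,y}\Psi)(s_1,s_2)=\Psi(s_1,ys_2)$. This gives the remaining assertions.
\end{proof}

\subsection{The boundary}

Let $C$ be a perfectoid field of characteristic $p$, and let $\varepsilon,\lambda\in1+\fm_C$ with $\varepsilon\neq1$. For $0<|c|<1$ put $\cR_c\eqdef\cO_C\langle(X/c)^{1/p^\infty}\rangle$. We view its elements as functions of $u\eqdef1+X$.

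\begin{lemma}\label{lem:amice}
Let $P$ be an $\cO_C$-module killed by a pseudo-uniformizer $\varpi$. Let $\Theta=(\Theta_c)\in\varprojlim_{|c|\to1}(P\otimes\cR_c)_*$ satisfy $\Theta(\varepsilon^bu)=\lambda^b\Theta(u)$ for all $b\in\Qp$. If $\lambda\notin\varepsilon^{\Qp}$, then $\Theta=0$. If $\lambda=1$, then $\Theta$ is constant.
\end{lemma}

\begin{proof}
Multiplying by an arbitrary element of $\fm_C$, we may suppose that $\Theta_c\in P\otimes\cR_c$. Fix $\delta>0$ and $b\in\Qp$. Take $m$ so large that $\varepsilon^{bp^m}\equiv1$ modulo $\varpi^{1+\delta}$, and then $c$ with $|c|^{p^m}\geq|\varpi|^\delta$. The $u^a$ and the $X^a$ with $0\leq a<p^m$ span the same space over $\FF_p$. Hence the module
\[
\cR'\eqdef\widehat{\bigoplus_{a\in\ZZ[1/p],\ 0\leq a<p^m}}u^a\,\cO_C\langle(X/c)^{p^m}\rangle
\]
satisfies $\varpi^\delta\cR_c\subseteq\cR'\subseteq\cR_c$. The substitution $u\mapsto\varepsilon^bu$ preserves each summand, and modulo $\varpi$ it acts on the $a$-th one by $\varepsilon^{ab}$. Write the image of $\Theta_c$ under $\varpi^\delta:P\otimes\cR_c\to P\otimes\cR'$ as $\sum_au^a\Theta_{c,a}$. Then $(\varepsilon^{ab}-\lambda^b)\Theta_{c,a}=0$.

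If $\lambda\notin\varepsilon^{\Qp}$, then $\inf_a|\varepsilon^a-\lambda|>0$. So for $b=p^{-n}$ with $n$ large, we have $|\varepsilon^{ab}-\lambda^b|\geq|\varpi|^\delta$ for all $a$. Thus $\varpi^{2\delta}\Theta_c=0$.

If $\lambda=1$, fix $c_0$, choose $m_0$ with $|c_0|^{p^{m_0}}\leq|\varpi|^{1+\delta}$, and take $m\geq m_0$. The same argument gives $\varpi^\delta\Theta_{c,a}=0$ for $a\notin p^{m_0}\ZZ$. The remaining summands restrict to constants in $\cR_{c_0}/\varpi$. Thus $\varpi^{2\delta}\Theta_{c_0}$ is constant. As $\delta$ is arbitrary, both assertions follow.
\end{proof}

\begin{proposition}\label{prop:boundary}
Let $x\in\cP(S)$ and $j\geq0$.
\begin{enumerate}
\item If $S$ is strictly totally disconnected and $\dv(y)$ is disjoint from $\fd_x$, then $\cW^j_\varpi(\cB_{\fd_x},y)$ is almost zero.
\item Let $x'\in\cP(S)$ and $y'\in(B_{f-1}\setminus\{0\})(S)$. There is an almost isomorphism
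\[
\cW^j_\varpi(\cB_{\fd_x},t_xy')\cong\cW^j_\varpi(\cB_{\fd_{x'}},t_{x'}y').
\]
It depends only on $(t_x,t_{x'},y')$, is functorial in $S$ and $\varpi$, and commutes with $\phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Writing $s_1=t_xs_0$ identifies $\cB_{\fd_x}$ with the stack $\cB$ over $S$ of points $i$ with an isomorphism $(s_0,s_2):\cO(1)\oplus\cO\cong\cE_i$. This stack does not depend on $x$. The group $B_1$ acts on it by $s_2\mapsto s_2+bs_0$, and $n(a)$ acts as $at_x\in B_1$.

(i) Passing to stalks, we may suppose that $S=\Spa(C,\cO_C)$ with $C$ algebraically closed; a change of $C^+$ is invisible in the almost category. Let $P\eqdef\cW^j_\varpi(\cB,y)$ and $\mu\in P$. For $S'=\Spa(R',R'^+)$ over $C$ and $b\in B_1(S')$, base change gives an element $\Theta(b)\eqdef b\mu\in(P\otimes_{\cO_C}R'^+)_*$. An element of a group acts trivially on the cohomology of that group, so $\Theta(b+at_x)=\chi_y(a)\Theta(b)$. The functor $S'\mapsto(P\otimes R'^+)_*$ is a v-sheaf, because $P$ is a filtered colimit of finite sums of cyclic torsion modules.

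On $X'_S$ we have the exact sequence $0\to\nu_*\cO\xrightarrow{t_x}\nu_*\cO(1)\to\mathcal{Q}\to0$, where $\mathcal{Q}$ has length one. Push it out along the map $\nu_*\cO\to\cO'(1)$ given by $a\mapsto\mathbf{e}(ay)$. We get
\[
0\to\cO'(1)\to\mathcal{G}\to\mathcal{Q}\to0.
\]
This sequence does not split. Otherwise, by duality for the trace of $\nu$, the section $y$ would be divisible by $t_x$. The sheaf of global sections of $\mathcal{G}$ is $(B_1\times(1+\cO^{\circ\circ}))/K$, and $\Theta$ extends to it by $(b,u)\mapsto u\Theta(b)$.

There is a surjection $\cO'(1)\to\mathcal{Q}$, whose kernel is generated by a section $\varepsilon\in1+\fm_C$. It lifts to $\mathcal{G}$, because $H^1(X'_S,\cO')=0$. The lift sends $\varepsilon$ to a section $\lambda$ of $\cO'(1)\subseteq\mathcal{G}$. If $\lambda$ were in $\varepsilon^{\Qp}$, we could correct the lift and split the sequence. So $\lambda\notin\varepsilon^{\Qp}$. The pullback of $\Theta$ along the lift is a function as in Lemma \ref{lem:amice}, with value $\mu$ at $u=1$. Hence $\mu$ is almost zero.

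(ii) Twist the action of $B_1$ on $\cO^+/\varpi$ by the inverse of the character $b\mapsto\mathbf{e}(by')$. The two groups are then the colimits of the cohomology of $\cB$ modulo $p^{-m}\OK t_x$ and modulo $p^{-m}\OK t_{x'}$, with the same equivariant coefficients.

Let $P$ be the first group. View $S$ as a space over $C\eqdef\Cp^\flat$ by $x$. For $\mu\in P$ define $\Theta(b)=b\mu$ as above, by base change to $S\times_CS'$. Now $\Theta$ is invariant under $Kt_x$. So it descends to the sheaf of sections of $\mathcal{Q}$, and we can pull it back along $\cO'(1)\to\mathcal{Q}$. By Lemma \ref{lem:amice} with $\lambda=1$ it is constant. Taking $S'=S$ and restricting to the diagonal, we see that $B_1(S)$ acts almost trivially on $P$.

Let $K\times K$ act on $\cB$ through $(a,a')\mapsto at_x+a't_{x'}$, and form the colimit of cohomology over its compact open subgroups. For a trivial module $P$ killed by $p$, the group $\varinjlim_{\cor}H^i(p^{-m}\OK,P)$ is $P$ if $i=f$, and is zero otherwise. By Hochschild--Serre the colimit for $K\times K$ in degree $j+f$ is therefore almost $P$. By symmetry it is also almost the second group. These identifications use only $t_x$, $t_{x'}$, $y'$ and a fixed basis of $\OK$, and so have the stated properties.
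\end{proof}

\section{The symmetry}\label{sec:sym}

We construct an action of $W_K^{f+1}\rtimes\fS_{f+1}$ on Whittaker vectors, and find a relation that it satisfies. The main results are Proposition \ref{prop:constant} and Proposition \ref{prop:collision}.

\subsection{Distinct points}

Let $S$ be strictly totally disconnected and $(x_0,\dots,x_f)\in\cP^{[f+1]}(S)$. Put $y\eqdef t_{x_1}\cdots t_{x_f}$ and $\fD\eqdef\sum_{i=0}^f\fd_{x_i}$. Lemma \ref{lem:torsion}, Lemma \ref{lem:primitive}, Proposition \ref{prop:cell} and Proposition \ref{prop:boundary}(i) give a natural isomorphism
\begin{equation}\label{eq:symmetry}
\WW(\bH)_y(S)\cong\Big(\varprojlim_\varpi H^1_c(\cY_\fD,\cL/\varpi)_*\Big)^{\phi=1}.
\end{equation}
The right side does not change when $W_K^{f+1}\rtimes\fS_{f+1}$ acts on $(x_0,\dots,x_f)$. So the pullback of $\WW(\bH)$ to $\cP^{[f+1]}$ is equivariant under this group. This structure commutes with $G^v$ and with the centre. By (G1) it therefore preserves $\WW(\bH_n)$, and there it commutes with $\TT$. We write $w^{(i)}$ for $w\in W_K$ placed in the $i$-th factor. The last assertions of Theorem \ref{thm:igusa} and of Proposition \ref{prop:cell} give the following.
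\begin{enumerate}[label=(S\arabic*)]
\item The element $w^{(0)}$ acts through the Galois action on $\bH_n$.
\item The subgroup $W_K^f\rtimes\fS_f$ acts through the $K\x$-equivariant structure on $\WW(\bH_n)$ given by $(a*u)(y)=\diag(1,a\inv)u(ay)$. Thus $au=\zeta(a)\,(a*u)$.
\end{enumerate}

\begin{lemma}\label{lem:connected}
Let $C$ be an algebraically closed perfectoid field over $k$. Let $\Sigma$ be a closed subset, consisting of classical points, of the punctured disc $\Spa k\dbra{T^{1/p^\infty}}\times\Spa C$. The preimage in $\cP\times\Spa C$ of the complement of $\Sigma$ is connected.
\end{lemma}

\begin{proof}
The quotient of $\cP$ by an open normal subgroup of $H_K$ has the form $\Spa k\dbra{T'^{1/p^\infty}}$. So the corresponding quotient of our space is again the complement of a set of classical points in a punctured disc. It is connected, since the non-classical points of a punctured Berkovich disc form a dense path-connected set. Now take an open and closed subset of our $H_K$-torsor. The largest normal subgroup which stabilizes its fibre over a point is open, and depends locally constantly on the point. Hence the subset comes from one of the connected quotients.
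\end{proof}

\begin{proposition}\label{prop:constant}
The spaces $\cP^{[m]}$ are connected. The pullback of $\WW(\bH_n)$ to $\cP^{[f]}$ is constant, with finite-dimensional value $V_n$. Consequently $W_K^{f+1}\rtimes\fS_{f+1}$ acts on $V_n$.
\end{proposition}

\begin{proof}
The projection $\cP^{[m+1]}\to\cP^{[m]}$ is a v-cover. Indeed, the class of $|x(T)|$ modulo $q$-th powers and roots depends only on $\fd_x$, and locally we can choose the new point in a class different from the others. The geometric fibres are connected by Lemma \ref{lem:connected}. As v-covers are topological quotient maps, the first assertion follows by induction.

Let $\gamma_i$ be a continuous $k$-automorphism of $\Cp^\flat$ with $\gamma_i(T)=T^{p^i}$. The map $x\mapsto(x\gamma_0,\dots,x\gamma_{f-1})$ sends $\cP$ into $\cP^\gen$. By Corollary \ref{cor:C} and Proposition \ref{prop:local}, the pullback of $\WW(\bH_n)$ along it is a local system of finite rank. It is constant, since $\Cp^\flat$ is algebraically closed.

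Let $Y\subseteq\cP^{[f]}\times\cP$ be the open subspace where the divisors of the $2f$ points $x_1,\dots,x_f,x\gamma_0,\dots,x\gamma_{f-1}$ are disjoint. On $Y$, the transpositions $(0\,i)$ allow us to replace the $x_i$ by the $x\gamma_{i-1}$ one at a time. So the pullback of $\WW(\bH_n)$ along $Y\to\cP^{[f]}$ is constant of finite rank. As above, this map is a v-cover with connected geometric fibres. Hence $\WW(\bH_n)$ is a local system on $\cP^{[f]}$, and its sections over $Y$ descend.
\end{proof}

\subsection{Colliding points}

Let $\mathsf{s}\eqdef(0\,1)\in\fS_{f+1}$.

\begin{proposition}\label{prop:collision}
For $\tau\in H_K$ we have $(\mathsf{s}-1)(\tau^{(0)}\tau^{(1)}-1)=0$ on $V_n$.
\end{proposition}

\begin{proof}
Fix an algebraically closed perfectoid field $C$, a pseudo-uniformizer $\varpi\in C$, and a point $(x^\circ,x_2,\dots,x_f)\in\cP^\gen(C)$. Put $c\eqdef x^\circ(T)$ and $y'\eqdef t_{x_2}\cdots t_{x_f}$. Let $S$ lie over $C$, and let $x_0,x_1\in\cP(S)$ with $|x_0(T)|=|x_1(T)|=|c|$. Then $(x_1,x_2,\dots,x_f)$ lies in $\cP^{[f]}(S)$. We can evaluate $u\in V_n$ at this point and apply $x_0^*$. This gives an almost element
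\[
u(x_0;x_1)\in\cW^1_\varpi(\cX_{\fd_{x_0}},t_{x_1}y')_*.
\]
We allow $x_0=x_1$. By (S1) and (S2) we have $(\tau^{(0)}\tau^{(1)}u)(x_0;x_1)=u(x_0\tau;x_1\tau)$. Put $u'\eqdef\tau^{(0)}\tau^{(1)}u-u$.

\emph{Step 1. There is $\delta<1$ such that $\varpi^\delta\partial u'(x^\circ;x^\circ)=0$.}

Let $S=\Spa(R,R^+)$ be the locus $|T|=|c|$ in $\cP\times\Spa C$, with its tautological point $x$ and its action of $H_K$. Let $P_\varpi\eqdef\cW^1_\varpi(\cB_{\fd_{x^\circ}},t_{x^\circ}y')$, computed over $C$. By Proposition \ref{prop:boundary}(ii) and base change, $\partial u(x;x)$ becomes an element $\mu_\varpi\in(P_\varpi\otimes_{\cO_C}R^+)_*$. As $\varpi$ varies, these elements form a compatible family fixed by $\phi$. Since $t_{x\tau}=t_x$, the element attached to $\tau^{(0)}\tau^{(1)}u$ is $(1\otimes\tau)\mu_\varpi$.

The ring $R^+$ is the completed union of rings $\cO_C\langle U^{\pm1/p^\infty}\rangle$, one for each finite separable extension $k\dbra{T'}$ of $k\dbra{T}$, where $U\in C\x T'$. The inclusions have torsion-free cokernels. So in one of these rings we have a unique expansion
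\[
\varpi^{1/p}\mu_\varpi=\sum_{a\in\Sigma}\mu_a\otimes U^a,\qquad\Sigma\subseteq\ZZ[1/p]\text{ finite}.
\]
Apply $\phi^{-m}$, and then the map $P_{\varpi^{1/Q^m}}\to P_\varpi$ induced by multiplication by $\varpi^{1-1/Q^m}$. The left side becomes $\varpi^\delta\mu_\varpi$, with $\delta\eqdef1-(1-1/p)Q^{-m}$. On the right side the exponents now lie in $Q^{-m}\Sigma$. But the exponents of $\varpi^\delta\mu_\varpi$ also lie in $\Sigma$. For $m$ large, only the exponent $0$ remains. So $\varpi^\delta\mu_\varpi$ is fixed by $\tau$. Specializing $x$ to $x^\circ$ proves the claim.

\emph{Step 2. We have $\mathsf{s}u'=u'$.}

Now let $S\eqdef\underline{\mathbb{N}\cup\{\infty\}}\times\Spa C$, which is strictly totally disconnected. Choose a sequence $c_m\to c$ in $C$, with $|c_m|=|c|$ and $c_m\notin k\dbra{c^{1/p^\infty}}$. It defines a point of $B_1\setminus\{0\}$ over $S$. This lifts to $x_1\in\cP(S)$, and we can arrange that $x_1=x^\circ$ at $\infty$. Let $x_0$ be the constant point $x^\circ$. Then $\fd_{x_0}$ and $\fd_{x_1}$ are disjoint at every $m\in\mathbb{N}$. Put $\fD\eqdef\fd_{x_0}+\fd_{x_1}+\dv(y')$. Let $\alpha_0$ and $\alpha_1$ be the maps of Proposition \ref{prop:cell} for the pairs $(\fd_{x_0},t_{x_1}y')$ and $(\fd_{x_1},t_{x_0}y')$.

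Take $\delta<\delta'<1$. The element $\varpi^{\delta'}\partial u'(x_0;x_1)$ vanishes at $\infty$ by Step 1, and at the other points by Proposition \ref{prop:boundary}(i). So $\varpi^{\delta'}u'(x_0;x_1)=\alpha_0(h)$ for some $h\in H^1_c(\cY_\fD,\cL/\varpi)$. By the definition of $\mathsf{s}$, the difference
\[
\alpha_1(h)-\varpi^{\delta'}(\mathsf{s}u')(x_1;x_0)\in\cW^1_\varpi(\cX_{\fd_{x_1}},t_{x_0}y')
\]
is almost zero at every $m\in\mathbb{N}$. The section $t_{x_0}y'$ is constant on $S$. So by Lemma \ref{lem:primitive} the last group is almost the module of locally constant functions from $\mathbb{N}\cup\{\infty\}$ to the group $\cW_\varpi(\bH)$ computed over $C$. Hence the difference is almost zero at $\infty$ as well. At $\infty$ we have $\alpha_0=\alpha_1$, so $\varpi^{\delta'}(u'-\mathsf{s}u')(x^\circ;x^\circ)$ is almost zero. By Lemma \ref{lem:torsion}, the section $u'-\mathsf{s}u'$ vanishes at one point. By Proposition \ref{prop:constant} it is zero.
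\end{proof}

\section{The main result}\label{sec:main}

We now determine the representations $V_n$ and prove Theorem \ref{thm:main}. Put $V\eqdef\varinjlim_nV_n$. By Proposition \ref{prop:constant}, $V_n$ is the stalk of $\WW(\bH_n)$ at a geometric point of $\cZ^\gen$. This stalk is an exact functor on $\cC$. So Proposition \ref{prop:divisible} gives
\begin{equation}\label{eq:divisible}
V=\fc_1V=\fc_2V.
\end{equation}

\begin{proposition}\label{prop:tensor}
There is a $\TT$-module $\cM$ such that $V\cong r^{\otimes(f+1)}\otimes_\TT\cM$ as a representation of $W_K^{f+1}\rtimes\fS_{f+1}$, with trivial action on $\cM$.
\end{proposition}

\begin{proof}
The algebra $\cA_0\eqdef\operatorname{End}_\TT(r)$ acts on each $\bH_n$ and commutes with $G$. So it acts on $V$ and commutes with $W_K^f\rtimes\fS_f$. By (S1), the factor of index $0$ of $W_K^{f+1}$ acts through $\cA_0$. Conjugating by $(0\,i)$, we get an action of a copy $\cA_i$ of $\cA_0$, through which the $i$-th factor acts. The group $\fS_{f+1}$ permutes these actions in the natural way, because $\fS_f$ centralizes $\cA_0$.

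Let $i\neq0$, $a\in\cA_0$, $b\in\cA_i$ and $c\in\fc_1$. Then $cb$ is a $\TT$-linear combination of elements $w^{(i)}$, so it commutes with $a$. Thus $ab-ba$ kills $\fc_1V=V$. It follows that the $\cA_i$ commute pairwise. By Morita equivalence $V=r^{\otimes(f+1)}\otimes_\TT\cM$, and $\fS_{f+1}$ acts by permutation of the factors tensored with some action on $\cM$.

Restrict the relation of Proposition \ref{prop:collision} to $\Sym^2r\otimes r^{\otimes(f-1)}\otimes\cM$. It says that $(\Sym^2r(\tau)-1)\otimes(\mathsf{s}|_\cM-1)=0$ for all $\tau\in H_K$. So $\mathsf{s}|_\cM-1$ kills $\fc_2\cM$, which is $\cM$ by \eqref{eq:divisible}. The conjugates of $\mathsf{s}$ generate $\fS_{f+1}$, so this group acts trivially on $\cM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By admissibility, finitely many elements of $\fm'$ suffice to cut out $\pi$. We take the finite set of places in \S\ref{sec:global} so large that they commute with $\TT$. By (G1), $\rbar\otimes\pi$ is the subrepresentation of $\Hom_\FF(\overline{M}^v,\bH_1)$ cut out by $U^v$ and by these elements. In particular $\pi$ is in $\cC$, and $D_A(\pi)$ is \'etale by Proposition \ref{prop:local}.

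By Proposition \ref{prop:constant}, the sheaf $\WW(\rbar\otimes\pi)$ is constant on $\cP^{[f]}$. Its value is a subspace of
\[
\Hom_\FF(\overline{M}^v,V_1)=\rbar^{\otimes(f+1)}\otimes_\FF\Hom_\FF(\overline{M}^v,\cM[\fm]).
\]
This subspace is stable under $\cA_0$. It is stable under $\fS_{f+1}$, because \eqref{eq:symmetry} commutes with $G^v$. So it is stable under all the $\cA_i$, and has the form $\rbar^{\otimes(f+1)}\otimes\FF^d$ for some $d\geq0$.

Remove the factor of index $0$. We find that the pullback of $\WW(\pi)$ to $\cP^{[f]}$ is $(\rbar_v^{\boxtimes f})^{\oplus d}$, for the equivariant structure $*$ of (S2). For the structure of \S\ref{sec:whit} we must twist each factor by $\zeta$. Now
\[
\rbar_v\otimes\det(\rbar_v)\inv\omega\inv\cong\rbar_v(1)^\vee.
\]
By Proposition \ref{prop:local} and duality, the pullback of $D_A(\pi)$ to $\cP^\gen$ is therefore $(\rbar_v(1)^{\boxtimes f})^{\oplus d}\otimes_\FF\cO$. Lemma \ref{lem:criterion} gives $D_A(\pi)\cong D_A^{\otimes}(\rbar_v(1))^{\oplus d}$.

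It remains to see that $d\geq1$. By (G2), $\Hom_{U^v}(\overline{M}^v,\Pi)$ is an admissible injective representation of $G_0$. Let $\Pi'$ be its direct summand on which the chosen elements of $\fm'$ act locally nilpotently. It contains $\pi$, so $\Pi'^\vee$ is a nonzero free $\Lambda$-module. Moreover $\pi$ is the joint kernel in $\Pi'$ of these elements and of generators of $\fm$. Proposition \ref{prop:nonzero} gives $D_A(\pi)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In this range $\gr(\pi^\vee)$ is determined by \cite[Thm.~2.1.2 and \S2.6]{BHHMS4}, with multiplicity one by \cite{Le19}. After inverting the $y_j$ it has rank $2^f$; for the upper bound, which is all we need, see also \cite[Thm.~3.3.2.1]{BHHMS2}. As $D_A^{\otimes}(\rbar_v(1))$ has rank $2^f$, we get $d=1$.
\end{proof}

\end{document}
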